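\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{cite}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\inner}[1]{\langle #1 \rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}{Example}
\newtheorem{Question}{Question}
\allowdisplaybreaks

\begin{document}

\title[Similarity to a truncated Toeplitz operator]{Similarity to a truncated Toeplitz operator: dimension-free approximate diagonalization}
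\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Truncated Toeplitz operators do not model all complex symmetric matrices up to unitary equivalence. We show that they do so up to a small perturbation and a similarity whose condition number does not depend on the size of the matrix. The underlying result concerns arbitrary matrices: every $n\times n$ contraction lies within $\epsilon$ of a matrix whose eigenvector condition number is bounded in terms of $\epsilon$ alone. This removes the dimension from Davies' approximate diagonalization problem. For the growth of the resolvent we obtain the constant $11/\epsilon$, which is of the best possible order. As a consequence, every quasidiagonal operator is a norm limit of algebraic quasidiagonal operators. This answers a question of Davidson, Herrero, and Salinas.
\end{abstract}

\maketitle

\section{Introduction}

The systematic study of truncated Toeplitz operators began with a paper of D.~Sarason \cite{Sarason}. All of these operators are complex symmetric \cite{GP}, and Garcia, Poore, and Ross \cite{GPR} asked whether they can serve as a model for complex symmetric operators in general. They proved that each complex symmetric matrix of size at most three is unitarily equivalent to a direct sum of truncated Toeplitz operators. They also showed how to decide, from the eigenvectors of a matrix with distinct eigenvalues, whether it is unitarily equivalent to a truncated Toeplitz operator with analytic symbol. R.~O'Loughlin \cite{OL} has recently shown that the direct sum statement fails in every dimension $n\geq 10$.

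If unitary equivalence is weakened to similarity, then the obstruction disappears, since every matrix is similar to a truncated Toeplitz operator \cite{CGRW}. However, that theorem rests on the Jordan form and gives no control over the similarity. Without such control, no information about norms or pseudospectra can be recovered from the model, and one cannot pass to infinite direct sums. Our aim is to supply this control, uniformly in the dimension, at the cost of an arbitrarily small perturbation.

We first fix some notation. Let $H^2$ be the Hardy space of the unit disk and let $H^\infty$ be the algebra of bounded analytic functions there. A nonconstant inner function $\Theta$ determines the \emph{model space} $\K_\Theta:=H^2\ominus\Theta H^2$, with orthogonal projection $P_\Theta$. For $\phi\in H^\infty$, the \emph{analytic truncated Toeplitz operator} $A_\phi^\Theta$ acts on $\K_\Theta$ by $A_\phi^\Theta f:=P_\Theta(\phi f)$. It is symmetric with respect to the conjugation $Cf:=\overline{fz}\Theta$, in the sense that $A_\phi^\Theta=C(A_\phi^\Theta)^*C$. Throughout the paper $z_j:=1-2^{-j}$, and $\Theta_n$ is the Blaschke product whose zeros are the first $n$ of these points ($1\leq n\leq\infty$). Matrices carry the operator norm. A matrix $M$ is a \emph{contraction} if $\norm{M}\leq1$ and is \emph{complex symmetric} if $M=M^t$. Its spectrum is denoted by $\sigma(M)$.

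\begin{Theorem}\label{TheoremModel}
For each $0<\epsilon<1$ there is a constant $c_\epsilon$ with the following property. If $n\geq1$ and $M\in{\bf M}_n(\C)$ is a contraction, then there exist $M'\in{\bf M}_n(\C)$, a polynomial $\phi$, and an invertible operator $X:\C^n\to\K_{\Theta_n}$ such that
\begin{equation*}
\norm{M-M'}\leq\epsilon,\qquad XM'X^{-1}=A_\phi^{\Theta_n},\qquad \norm{X}\norm{X^{-1}}\leq c_\epsilon .
\end{equation*}
If $M$ is complex symmetric, then we can also arrange that $M'$ is complex symmetric and that $\inner{Xu,CXv}=v^tu$ for all $u,v\in\C^n$.
\end{Theorem}

The points $z_j$ form an interpolating sequence, so the operators $A_\phi^{\Theta_n}$ are diagonalized by similarities whose condition numbers stay bounded. The substance of Theorem \ref{TheoremModel} is therefore a statement about eigenvectors. The \emph{eigenvector condition number} of a diagonalizable matrix $A$ is
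\begin{equation*}
\kappa(A):=\inf\big\{\norm{X}\norm{X^{-1}}: X^{-1}AX\text{ is diagonal}\big\}.
\end{equation*}
Our main result is the following.

\begin{Theorem}\label{TheoremMain}
For each $0<\epsilon<1$ there are a finite set $\Lambda_\epsilon\subset\C$ and a constant $\kappa_\epsilon$ such that every contraction $M\in{\bf M}_n(\C)$, for every $n$, lies within $\epsilon$ of a diagonalizable matrix $M'$ with
\begin{equation*}
\sigma(M')\subseteq\Lambda_\epsilon,\qquad \kappa(M')\leq\kappa_\epsilon .
\end{equation*}
For some absolute constant $c$ one may take
\begin{equation}\label{eq-Bounds}
\#\Lambda_\epsilon\leq c\,\epsilon^{-2}\log(2/\epsilon),\qquad \log\kappa_\epsilon\leq c\,\epsilon^{-2}\log^2(2/\epsilon).
\end{equation}
If $M$ is complex symmetric, then $M'$ can be chosen complex symmetric, with a larger finite set and a larger constant which again depend only on $\epsilon$.
\end{Theorem}

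The problem of approximating a matrix by one with well-conditioned eigenvectors is due to E.B.~Davies \cite{Davies}, who conjectured a bound which is proportional to $1/\epsilon$ for each fixed $n$. Banks, Kulkarni, Mukherjee, and Srivastava \cite{BKMS} proved this conjecture by adding a Gaussian matrix. Their estimate is $\kappa(M')\leq 4n^{3/2}(1+1/\epsilon)$. To our knowledge, no bound independent of $n$ was previously available.

The first estimate in \eqref{eq-Bounds} is optimal apart from the logarithm. We do not know the true size of $\kappa_\epsilon$. For resolvents and for individual spectral projections, on the other hand, we obtain the correct order in both $n$ and $\epsilon$.

\begin{Theorem}\label{TheoremResolvent}
If $M\in{\bf M}_n(\C)$ is a contraction and $0<\epsilon<1$, then there is a matrix $A$ such that $\norm{M-A}\leq\epsilon$ and
\begin{equation}\label{eq-LRG}
\norm{(A-z)^{-1}}\leq\frac{11}{\epsilon\,\dist(z,\sigma(A))},\qquad z\notin\sigma(A).
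\end{equation}
In particular, $A$ is diagonalizable and the spectral projection of each of its eigenvalues has norm at most $11/\epsilon$. If $M$ is complex symmetric, then $A$ can be chosen complex symmetric.
\end{Theorem}

In the language of \cite{TE}, for every $\eta>0$ the $\eta$-pseudospectrum of $A$ lies within $11\eta/\epsilon$ of its spectrum. The number $11$ cannot be replaced by anything smaller than $1/5$, even for Toeplitz matrices. Together with Lemma \ref{LemmaKappa} below, Theorem \ref{TheoremResolvent} also gives $\kappa(A)\leq11n/\epsilon$, which improves the power of $n$ in \cite{BKMS}.

Uniformity in $n$ has consequences in infinite dimensions. An operator on a separable, infinite-dimensional Hilbert space is \emph{block-diagonal} if it is an orthogonal direct sum of matrices. It is \emph{quasidiagonal} if it is a norm limit of block-diagonal operators \cite{Halmos}. Every quasidiagonal operator is known to be a limit of algebraic operators \cite{Herrero}. Davidson, Herrero, and Salinas \cite{DHS} asked whether the algebraic approximants can themselves be chosen quasidiagonal (see also \cite{MRZ}). The answer is affirmative.

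\begin{Corollary}\label{CorollaryQD}
Every quasidiagonal operator is a norm limit of block-diagonal operators, each of which is algebraic and is similar to an analytic truncated Toeplitz operator on $\K_{\Theta_\infty}$.
\end{Corollary}

Our perturbation is not random. It maximizes the sum of the squared moduli of the eigenvalues, less a quadratic penalty. Testing this maximum against rank-one matrices bounds the area of the level sets of every matrix entry of the resolvent. The idea of controlling condition numbers through such areas appears in \cite{BKMS}, and integrability of the resolvent after a random perturbation is central to the work of Haagerup and Schultz \cite{HS}. Those estimates hold on average, whereas an extremal matrix satisfies them for each pair of vectors separately.

The paper is organized as follows. Theorem \ref{TheoremResolvent} is proved in Section \ref{SectionProof}. Theorem \ref{TheoremMain} is proved for general matrices in Section \ref{SectionGeneral} and for complex symmetric matrices in Section \ref{SectionSymmetric}. In Section \ref{SectionModels} we deduce Theorem \ref{TheoremModel} and Corollary \ref{CorollaryQD}. Section \ref{SectionLower} contains the lower bounds, and Section \ref{SectionOpen} lists some open problems.

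\section{Proof of Theorem \ref{TheoremResolvent}}\label{SectionProof}

We treat the general case and the symmetric case together. Let $\V$ be either ${\bf M}_n(\C)$ or its subspace of complex symmetric matrices. In both cases $\V$ is closed under adjoints and under taking polynomials of an element. Call a pair $(x,y)$ of unit vectors \emph{admissible} if $xy^*\in\V$. By Takagi's factorization \cite[Sect.~4.4]{HJ}, a complex symmetric matrix can be written as
\begin{equation}\label{eq-Takagi}
S=\sum_j s_ju_ju_j^t,\qquad s_1\geq s_2\geq\cdots>0,
\end{equation}
with orthonormal vectors $u_j$. The pair $(\overline{u_1},u_1)$ is admissible and $\inner{S\overline{u_1},u_1}=s_1=\norm{S}$. Hence in both cases
\begin{equation}\label{eq-Norm}
\norm{S}=\max\big\{|\inner{Sx,y}|:(x,y)\text{ is admissible}\big\},\qquad S\in\V.
\end{equation}

Let $\Phi(B)$ denote the sum of the squared moduli of the eigenvalues of $B$, counted with algebraic multiplicity. This function is continuous. Schur's triangularization theorem shows that $\Phi(B)\leq\norm{B}_2^2$, where $\norm{\cdot}_2$ is the Hilbert--Schmidt norm. Fix a contraction $M\in\V$ and set
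\begin{equation*}
K:=\frac{4e}{\epsilon}<\frac{11}{\epsilon},\qquad \beta:=\frac{K^2}{e}.
\end{equation*}
Since $\beta>1$, the function
\begin{equation}\label{eq-Functional}
E\mapsto\Phi(M+E)-\beta\norm{E}_2^2
\end{equation}
tends to $-\infty$ as $\norm{E}_2\to\infty$. It therefore attains its maximum on $\V$. Let $E$ be a maximizer and put $A:=M+E$. Then
\begin{equation}\label{eq-Max}
\Phi(A+Z)-\Phi(A)\leq2\beta\Re\tr(E^*Z)+\beta\norm{Z}_2^2,\qquad Z\in\V.
\end{equation}
We will show that this matrix $A$ has the required properties. In what follows, $da$ denotes area measure.

\begin{Lemma}\label{LemmaJensen}
If $(x,y)$ is admissible and $r(z):=\inner{(A-z)^{-1}x,y}$, then
\begin{equation}\label{eq-Key}
\int_\C\log^+|t\,r(z)|\,da(z)\leq\frac{\pi}{2}\beta t^2\qquad\text{for all $t>0$.}
\end{equation}
\end{Lemma}

\begin{proof}
The mean of $\log|\lambda-z|$ over the circle $|z|=s$ is $\log\max\{s,|\lambda|\}$. Integrating in polar coordinates gives
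\begin{equation}\label{eq-Potential}
\frac2\pi\int_{|z|<R}\log|\lambda-z|\,da(z)=|\lambda|^2+R^2(2\log R-1),\qquad|\lambda|\leq R.
\end{equation}
Let $|\zeta|=t$ and $R>\norm{A}+t$. Sum \eqref{eq-Potential} over the eigenvalues of $A+\zeta xy^*$ and over those of $A$, and subtract. Since
\begin{equation*}
\det(A+\zeta xy^*-z)=\big(1+\zeta r(z)\big)\det(A-z),
\end{equation*}
the result is
\begin{equation*}
\Phi(A+\zeta xy^*)-\Phi(A)=\frac2\pi\int_{|z|<R}\log|1+\zeta r(z)|\,da(z).
\end{equation*}
By \eqref{eq-Max}, this is at most $2\beta\Re\big(\zeta\tr(E^*xy^*)\big)+\beta t^2$. Now average over the circle $|\zeta|=t$. The term linear in $\zeta$ disappears, while the mean of $\log|1+\zeta r(z)|$ is $\log^+|t\,r(z)|$. Letting $R\to\infty$ yields \eqref{eq-Key}.
\end{proof}

\begin{Lemma}\label{LemmaScalar}
Let $r$ be a rational function which satisfies \eqref{eq-Key}.
\begin{enumerate}\addtolength{\itemsep}{0.25\baselineskip}
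\item[(i)] If $r$ has no pole in the disk $|z-z_0|<d$, then $|r(z_0)|\leq K/d$.
\item[(ii)] For every $R>0$ we have $\int_{|z|<R}|r|\,da\leq2\pi KR$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) The function $\log^+|t\,r|$ is subharmonic on the disk, so \eqref{eq-Key} gives
\begin{equation*}
\log^+|t\,r(z_0)|\leq\frac{\beta t^2}{2d^2}.
\end{equation*}
The choice $t=d/\sqrt\beta$ yields $|r(z_0)|\leq\sqrt{e\beta}/d=K/d$.
\medskip

\noindent(ii) Given $s>0$, take $t=\sqrt e/s$ in \eqref{eq-Key}. The integrand exceeds $1/2$ on the set $\{|r|>s\}$, so the area of this set is at most $\pi K^2/s^2$. Therefore
\begin{equation*}
\int_{|z|<R}|r|\,da\leq\int_0^\infty\min\Big\{\pi R^2,\frac{\pi K^2}{s^2}\Big\}\,ds=2\pi KR.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremResolvent}]
Since $(A-z)^{-1}\in\V$, it follows from \eqref{eq-Norm} and Lemmas \ref{LemmaJensen} and \ref{LemmaScalar} that
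\begin{equation*}
\norm{(A-z)^{-1}}\leq\frac{K}{\dist(z,\sigma(A))}.
\end{equation*}
This implies \eqref{eq-LRG}. In particular, the poles of the resolvent are simple. Thus $A$ is diagonalizable and
\begin{equation*}
(A-z)^{-1}=\sum_{\lambda\in\sigma(A)}\frac{P_\lambda}{\lambda-z},
\end{equation*}
where the spectral projections $P_\lambda$ belong to $\V$ and satisfy $\norm{P_\lambda}\leq K$.

It remains to prove that $\norm{E}\leq\epsilon$. We claim that
\begin{equation}\label{eq-Euler}
\beta E^*=A^\sharp,\qquad\text{where}\quad A^\sharp:=\sum_{\lambda\in\sigma(A)}\overline\lambda P_\lambda .
\end{equation}
Surround each $\lambda\in\sigma(A)$ by a small circle $\gamma_\lambda$. If $Z$ is small, then $A+Z$ has $\rank P_\lambda$ eigenvalues inside $\gamma_\lambda$, and their sum is
\begin{equation*}
\frac1{2\pi i}\int_{\gamma_\lambda}z\,\tr(z-A-Z)^{-1}\,dz=\lambda\rank P_\lambda+\tr(P_\lambda Z)+O(\norm{Z}^2).
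\end{equation*}
Applying the inequality $|\mu|^2\geq|\lambda|^2+2\Re\overline\lambda(\mu-\lambda)$ to each of these eigenvalues $\mu$, we obtain
\begin{equation*}
\Phi(A+Z)-\Phi(A)\geq2\Re\tr(A^\sharp Z)-O(\norm{Z}^2).
\end{equation*}
Compare this with \eqref{eq-Max} for $Z=t(A^\sharp-\beta E^*)^*\in\V$. We find that
\begin{equation*}
2t\norm{A^\sharp-\beta E^*}_2^2\leq O(t^2)
\end{equation*}
as $t\to0^+$, which proves \eqref{eq-Euler}.

Let $R:=1+\norm{E}$, so that $\sigma(A)$ lies in the disk $|z|\leq R$. For $|\lambda|\leq R$, the integral of $(\lambda-z)^{-1}$ over this disk is $\pi\overline\lambda$. Hence
\begin{equation*}
A^\sharp=\frac1\pi\int_{|z|<R}(A-z)^{-1}\,da(z).
\end{equation*}
By \eqref{eq-Norm} and Lemma \ref{LemmaScalar}(ii), we have $\norm{A^\sharp}\leq2KR$. In view of \eqref{eq-Euler},
\begin{equation*}
\norm{E}\leq\frac{2K}{\beta}(1+\norm{E})=\frac\epsilon2(1+\norm{E}),
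\end{equation*}
whence $\norm{E}\leq\epsilon/(2-\epsilon)\leq\epsilon$.
\end{proof}

The same argument applies to the diagonal blocks of a triangular form of $A$. The essential point is that the resulting estimate involves only the spectrum of the block.

\begin{Lemma}\label{LemmaBlock}
Let $\V={\bf M}_n(\C)$ and let $A$ be as above. If $A$ is block upper triangular with respect to an orthogonal decomposition of $\C^n$, then each diagonal block $B$ satisfies
\begin{equation*}
\norm{(B-z)^{-1}}\leq\frac{11}{\epsilon\,\dist(z,\sigma(B))},\qquad z\notin\sigma(B).
\end{equation*}
\end{Lemma}

\begin{proof}
If $x,y$ are unit vectors in the subspace on which $B$ acts, then the rational functions $\inner{(B-z)^{-1}x,y}$ and $\inner{(A-z)^{-1}x,y}$ coincide. This function satisfies \eqref{eq-Key} and its poles lie in $\sigma(B)$. Now apply Lemma \ref{LemmaScalar}(i).
\end{proof}

\section{General matrices}\label{SectionGeneral}

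Bounds on the individual spectral projections control the eigenvector condition number only when there are few distinct eigenvalues. We record the standard estimate.

\begin{Lemma}\label{LemmaKappa}
If $A$ is diagonalizable and has at most $m$ distinct eigenvalues, with spectral projections $P_\lambda$, then $\kappa(A)\leq m\max_\lambda\norm{P_\lambda}$.
\end{Lemma}

\begin{proof}
Let $G=\sum_\lambda P_\lambda^*P_\lambda$. Since $\sum_\lambda P_\lambda=I$, the Cauchy--Schwarz inequality gives
\begin{equation*}
m^{-1}I\leq G\leq m\max_\lambda\norm{P_\lambda}^2I.
\end{equation*}
Each $GP_\lambda=P_\lambda^*P_\lambda$ is self-adjoint. Hence the idempotents $G^{1/2}P_\lambda G^{-1/2}$ are self-adjoint and $G^{1/2}AG^{-1/2}$ is normal.
\end{proof}

To reduce the number of eigenvalues, we use a renorming argument of a kind familiar from the theory of approximation by nilpotent operators (see \cite{Herrero}).

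\begin{Lemma}\label{LemmaNilpotent}
Let $h>0$ and $K\geq1$, and let $\ell$ be an integer with $2^\ell\geq3K$. Suppose that a matrix $N$ has its spectrum in $|z|\leq h$ and satisfies $\norm{(N-z)^{-1}}\leq K/h$ for $|z|=2h$. Then there are mutually orthogonal projections $Q_0,Q_1,\ldots,Q_{\ell-1}$, some possibly zero, whose sum is $I$ and such that
\begin{equation*}
\Big\|N-\sum_{p<q}Q_pNQ_q\Big\|\leq16h .
\end{equation*}
\end{Lemma}

\begin{proof}
Cauchy's formula gives $\norm{N^j}\leq2K(2h)^j$ for $j\geq0$. Consequently
\begin{equation*}
G:=\sum_{j=0}^\infty(4h)^{-2j}{N^*}^jN^j
\end{equation*}
satisfies $I\leq G\leq\frac{16}{3}K^2I$ and $N^*GN\leq16h^2G$. The last inequality means that $\norm{G^{1/2}NG^{-1/2}}\leq4h$. Let $Q_p$ be the spectral projection of $G^{1/2}$ for the interval $[2^p,2^{p+1})$. These projections sum to $I$, and
\begin{equation*}
\norm{Q_pNQ_q}\leq4h\,\norm{Q_pG^{-1/2}}\,\norm{G^{1/2}Q_q}\leq8h\,2^{q-p}.
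\end{equation*}
For fixed $d\geq0$, the terms of $\sum_qQ_{q+d}NQ_q$ have mutually orthogonal initial spaces and mutually orthogonal ranges. This sum therefore has norm at most $8h\,2^{-d}$. Summing over $d$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremMain} for general matrices]
Let $A$ be the matrix constructed in Section \ref{SectionProof}, with $\V={\bf M}_n(\C)$ and with $\epsilon/2$ in place of $\epsilon$. Thus $\norm{M-A}\leq\epsilon/2$. Set
\begin{equation*}
K:=\frac{22}{\epsilon},\qquad h:=\frac{\epsilon}{34},\qquad\ell:=\lceil\log_2(3K)\rceil,
\end{equation*}
and define
\begin{equation*}
\Lambda_\epsilon:=\Big\{w+\frac{ph}{\ell}\,:\,w\in h(\Z+i\Z),\ |w|\leq\frac74,\ p=0,1,\ldots,\ell-1\Big\}.
\end{equation*}
This set lies in $|z|\leq2$, its points are at least $h/\ell$ apart, and its cardinality $m$ satisfies the first estimate in \eqref{eq-Bounds}.

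Partition the plane into half-open squares of side $h$ with centers $w\in h(\Z+i\Z)$. Only squares with $|w|\leq7/4$ meet $\sigma(A)$. In Schur's theorem the eigenvalues may be placed in any order. Hence $A$ is block upper triangular with respect to an orthogonal decomposition $\C^n=\bigoplus_wH_w$ in which the diagonal block $A_w$ has its spectrum in the square centered at $w$.

By Lemma \ref{LemmaBlock}, the matrix $N=A_w-wI$ satisfies the hypotheses of Lemma \ref{LemmaNilpotent}. With the projections $Q_p$ on $H_w$ furnished by that lemma, replace $A_w$ by
\begin{equation*}
\sum_{p=0}^{\ell-1}\Big(w+\frac{ph}{\ell}\Big)Q_p+\sum_{p<q}Q_pNQ_q .
\end{equation*}
This changes $A_w$ by at most $17h=\epsilon/2$. Do this for every $w$, leave the other blocks of $A$ as they are, and call the result $M'$. Since $M'-A$ is block diagonal, $\norm{M'-A}\leq\epsilon/2$. Thus $\norm{M-M'}\leq\epsilon$.

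With respect to the finer decomposition given by the ranges of all of the $Q_p$, the matrix $M'$ is block upper triangular. Its diagonal blocks are scalar, and the scalars are distinct elements of $\Lambda_\epsilon$. Therefore $\prod_{\lambda\in\Lambda_\epsilon}(M'-\lambda)=0$. It follows that $M'$ is diagonalizable, with spectral projections
\begin{equation*}
P_\lambda=\prod_{\mu\in\Lambda_\epsilon\setminus\{\lambda\}}\frac{M'-\mu}{\lambda-\mu}.
\end{equation*}
Since $\norm{M'}\leq2$, we have $\norm{P_\lambda}\leq(4\ell/h)^{m-1}$. Lemma \ref{LemmaKappa} now gives
\begin{equation*}
\kappa(M')\leq m(4\ell/h)^{m-1},
\end{equation*}
which yields the second estimate in \eqref{eq-Bounds}.
\end{proof}

\section{The complex symmetric case}\label{SectionSymmetric}

The triangular modification of the preceding section does not preserve symmetry. We will instead apply its conclusion to the compression of $M$ to a large isotropic subspace. A subspace $L\subseteq\C^n$ is \emph{isotropic} if $u^tv=0$ for all $u,v\in L$. Equivalently, $L$ is orthogonal to its complex conjugate $\overline L$.

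Given such an $L$, let the columns of $U$ be an orthonormal basis of $L$. The space $L_0:=(L\oplus\overline L)^\perp$ is invariant under complex conjugation, so it has a real orthonormal basis. Let this basis form the columns of $V$. If $S$ is complex symmetric, then its matrix with respect to the columns of the unitary $(U\,|\,V\,|\,\overline U)$ has the form
\begin{equation}\label{eq-Three}
\begin{pmatrix}B&*&*\\ *&Z&*\\ U^tSU&*&B^t\end{pmatrix},\qquad B=U^*SU,\quad Z=V^tSV=Z^t.
\end{equation}
Let $B'$ be arbitrary and let $Z'$ be complex symmetric. Replacing $B,Z,B^t$ in \eqref{eq-Three} by $B',Z',{B'}^t$ amounts to adding
\begin{equation*}
U(B'-B)U^*+V(Z'-Z)V^t+\overline U(B'-B)^tU^t
\end{equation*}
to $S$. This perturbation is complex symmetric, and its norm is the larger of $\norm{B'-B}$ and $\norm{Z'-Z}$.

The next lemma is a classical fact about pairs of quadrics (see \cite{Reid}).

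\begin{Lemma}\label{LemmaIsotropic}
If $S\in{\bf M}_n(\C)$ is complex symmetric and has distinct eigenvalues, then there is an isotropic subspace $L$ such that $\dim L_0\leq2$ and $u^tSv=0$ for all $u,v\in L$.
\end{Lemma}

\begin{proof}
Let $v_1,v_2,\ldots,v_n$ be eigenvectors for the eigenvalues $\lambda_1,\lambda_2,\ldots,\lambda_n$. Symmetry gives $v_i^tv_j=0$ for $i\neq j$. Since the $v_j$ form a basis, we may normalize them so that $v_j^tv_j=1$. Let $\chi(z)=\prod_j(z-\lambda_j)$ and put $x=\sum_j\chi'(\lambda_j)^{-1/2}v_j$, with any choice of square roots. Then $x$ is a cyclic vector for $S$, and the residue theorem gives
\begin{equation*}
x^tS^px=\sum_{j=1}^n\frac{\lambda_j^p}{\chi'(\lambda_j)}=0,\qquad0\leq p\leq n-2.
\end{equation*}
Take $L$ to be the span of $x,Sx,\ldots,S^{k-1}x$, where $k=\lfloor(n-1)/2\rfloor$.
\end{proof}

\begin{Lemma}\label{LemmaOrthogonal}
Let $S$ be complex symmetric, with spectral projections $P_\lambda$ onto its generalized eigenspaces. There is a matrix $Q$ such that
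\begin{equation*}
Q^{-1}=Q^t,\qquad\norm{Q}^2\leq\sum_\lambda\norm{P_\lambda},\qquad Q^tSQ=\bigoplus_\lambda(\lambda I+N_\lambda),
\end{equation*}
where each $N_\lambda$ is complex symmetric and nilpotent.
\end{Lemma}

\begin{proof}
Each $P_\lambda$ is a polynomial in $S$ and is therefore complex symmetric. By \eqref{eq-Takagi}, we may write $P_\lambda=Q_\lambda Q_\lambda^t$, where the columns of $Q_\lambda$ form a basis for the range of $P_\lambda$ and $\norm{Q_\lambda}^2=\norm{P_\lambda}$. Placing the $Q_\lambda$ side by side produces a square matrix $Q$ with $QQ^t=\sum_\lambda P_\lambda=I$ and $QQ^*=\sum_\lambda Q_\lambda Q_\lambda^*$. The assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremMain} for complex symmetric matrices]
In this proof, a quantity is called \emph{bounded} if it is at most some function of $\epsilon$ alone. It suffices to find an approximant within $6\epsilon$ of $M$. Matrices with distinct eigenvalues are dense among the complex symmetric matrices, since the discriminant is a nonzero polynomial on that space. At a cost of $\epsilon$, we may therefore assume that the contraction $M$ has distinct eigenvalues. Let $\Lambda_\epsilon$ be the set from Section \ref{SectionGeneral}, let $m=\#\Lambda_\epsilon$, and put $p(z)=\prod_{\lambda\in\Lambda_\epsilon}(z-\lambda)$.
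\medskip

\noindent\textbf{Step 1}: \emph{Bounding the degree of the minimal polynomial.}
Write $M$ in the form \eqref{eq-Three}, using the subspace from Lemma \ref{LemmaIsotropic}. The lower left block vanishes and the middle block has size at most two. By Section \ref{SectionGeneral}, there is a matrix $B'$ with $\norm{B'-B}\leq\epsilon$ and $p(B')=0$. Replacing $B,B^t$ by $B',{B'}^t$ yields a complex symmetric matrix $M_1$ with $\norm{M_1-M}\leq\epsilon$. It is unitarily equivalent to $G+F$, where
\begin{equation*}
G=\begin{pmatrix}B'&0&*\\0&0&0\\0&0&{B'}^t\end{pmatrix},\qquad\rank F\leq4.
\end{equation*}
The polynomial $zp(z)^2$, which has degree $2m+1$, annihilates $G$. Hence the span of the ranges of $G^jF$, $j\geq0$, has dimension at most $4(2m+1)$. This span is invariant under both $G$ and $G+F$, and these two matrices induce the same operator on the quotient by it. Therefore the minimal polynomial of $M_1$ has degree at most $d:=5(2m+1)$.
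\medskip

\noindent\textbf{Step 2}: \emph{Separating the eigenvalues.}
Now let $L$ be maximal among the isotropic subspaces which are invariant under $M_1$. By symmetry, the space
\begin{equation*}
L\oplus L_0=\{x:x^tu=0\text{ for all }u\in L\}
\end{equation*}
is also invariant. Thus the representation \eqref{eq-Three} of $M_1$ for this new $L$ is block upper triangular. We again denote its diagonal blocks by $B,Z,B^t$. They have norm at most $2$.

If $Z$ had an eigenvector $y$ with $y^ty=0$, then $L+\C Vy$ would be a larger invariant isotropic subspace. Every two-dimensional complex subspace contains a nonzero vector $y$ with $y^ty=0$, so the eigenspaces of $Z$ are one-dimensional. The characteristic polynomial of $Z$ therefore equals its minimal polynomial, which divides that of $M_1$. Hence $Z$ has size at most $d$.

For each size up to $d$, the complex symmetric matrices whose eigenvalues are simple and lie outside $2\Lambda_\epsilon$ form a dense set. By compactness, finitely many of them suffice to approximate every complex symmetric matrix of norm at most $2$ to within $\epsilon$. We may thus choose such a matrix $Z'$, from a finite list depending only on $\epsilon$, with $\norm{Z'-Z}\leq\epsilon$. Applying Section \ref{SectionGeneral} to $B/2$, we also find $B'$ with $\norm{B'-B}\leq2\epsilon$ and $p(B'/2)=0$. Let $M_2$ be the complex symmetric matrix obtained by replacing $B,Z,B^t$ with $B',Z',{B'}^t$. Then $\norm{M_2-M_1}\leq2\epsilon$, and $M_2$ is annihilated by
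\begin{equation*}
q(z):=p(z/2)^2\det(z-Z').
\end{equation*}
The roots of $q$ are at most double, and $q$ belongs to a finite list which depends only on $\epsilon$. The spectral projections of $M_2$ are obtained by evaluating at $M_2$ certain polynomials determined by $q$. Since $\norm{M_2}\leq4$, their norms are bounded, as is their number.
\medskip

\noindent\textbf{Step 3}: \emph{Splitting the Jordan blocks.}
By Lemma \ref{LemmaOrthogonal}, we have $Q^tM_2Q=\bigoplus_\lambda(\lambda I+N_\lambda)$, where $\norm{Q}=\norm{Q^{-1}}$ is bounded and $N_\lambda^2=0$. The norms of the $N_\lambda$ are bounded as well. Let $\tau:=\epsilon/\norm{Q}^2$.

Write $N_\lambda=\sum_js_ju_ju_j^t$ as in \eqref{eq-Takagi}. The equation $N_\lambda^2=0$ says that $u_j^tu_k=0$ for all $j,k$. Hence the vectors $u_j$ and $\overline{u_j}$ together form an orthonormal set. The matrix
\begin{equation*}
N_\lambda':=N_\lambda+\tau\sum_j\big(u_ju_j^t+\overline{u_j}\,\overline{u_j}^{\,t}\big)
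\end{equation*}
is complex symmetric and lies within $\tau$ of $N_\lambda$. It is unitarily equivalent to the direct sum of a zero matrix and the matrices
\begin{equation*}
\begin{pmatrix}0&s_j+\tau\\ \tau&0\end{pmatrix}.
\end{equation*}
Conjugation by $\diag(\sqrt{1+s_j/\tau},1)$ makes the $j$th of these self-adjoint. Therefore
\begin{equation*}
M_3:=Q\Big(\bigoplus_\lambda(\lambda I+N_\lambda')\Big)Q^t
\end{equation*}
is complex symmetric, lies within $\epsilon$ of $M_2$, and satisfies
\begin{equation*}
\kappa(M_3)\leq\norm{Q}^2\max_\lambda\sqrt{1+\norm{N_\lambda}/\tau}.
\end{equation*}
The right-hand side is at most some $\kappa_0$ which depends only on $\epsilon$.

Finally, let $f$ be a polynomial which sends each eigenvalue of $M_3$ to a nearest point of the lattice $(\epsilon/\kappa_0)(\Z+i\Z)$. Then $M':=f(M_3)$ is complex symmetric, $\kappa(M')\leq\kappa_0$, and $\norm{M'-M_3}\leq\epsilon$. The eigenvalues of $M'$ are lattice points of modulus at most $6$, so they lie in a finite set which depends only on $\epsilon$. The five perturbations that we have made total at most $6\epsilon$.
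\end{proof}

\section{Truncated Toeplitz models}\label{SectionModels}

Let $\Theta=\Theta_n$, where $1\leq n\leq\infty$. The normalized kernels and conjugate kernels at the zeros of $\Theta$ are
\begin{equation*}
k_{z_j}=\frac{\sqrt{1-z_j^2}}{1-z_jz},\qquad\tilde k_{z_j}=Ck_{z_j}=\frac{\sqrt{1-z_j^2}\,\Theta(z)}{z-z_j},
\end{equation*}
and $A_\phi^\Theta\tilde k_{z_j}=\phi(z_j)\tilde k_{z_j}$ for all $\phi\in H^\infty$ (see \cite{GPR}). Since $(z_j)$ is an interpolating sequence, the theorems of Carleson and of Shapiro and Shields \cite{Nikolski} provide the following facts.
\begin{enumerate}\addtolength{\itemsep}{0.25\baselineskip}
\item[(i)] Every bounded sequence has the form $(\phi(z_j))$ for some $\phi\in H^\infty$.
\item[(ii)] The vectors $k_{z_j}$, and hence the vectors $\tilde k_{z_j}$, form a Riesz basis of $\K_\Theta$ with constants independent of $n$.
\item[(iii)] There is a $\delta>0$, independent of $n$, such that $\delta\leq(1-z_j^2)|\Theta'(z_j)|\leq1$ at each zero $z_j$ of $\Theta$.
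\end{enumerate}
Let $\omega_j$ be a square root of $(1-z_j^2)\Theta'(z_j)$, and define $Y:\C^n\to\K_\Theta$ by $Ye_j=\tilde k_{z_j}/\omega_j$. Here $\C^n$ means $\ell^2$ if $n=\infty$. By (ii) and (iii), $\norm{Y}\norm{Y^{-1}}$ is at most an absolute constant. Moreover, $\inner{\tilde k_{z_i},k_{z_j}}$ equals $\omega_j^2$ if $i=j$ and vanishes otherwise. Thus
\begin{equation}\label{eq-Y}
Y^{-1}A_\phi^\Theta Y=\diag\big(\phi(z_j)\big),\qquad\inner{Yu,CYv}=v^tu.
\end{equation}

\begin{proof}[Proof of Theorem \ref{TheoremModel}]
Take $M'$ from Theorem \ref{TheoremMain} and write $M'=QDQ^{-1}$, where $D$ is diagonal and $\norm{Q}\norm{Q^{-1}}$ is bounded in terms of $\epsilon$. In the complex symmetric case, we take $Q$ from Lemma \ref{LemmaOrthogonal}, so that $Q^{-1}=Q^t$. This choice is permissible because $M'$ is diagonalizable, the number of its distinct eigenvalues is bounded in terms of $\epsilon$, and its spectral projections have norm at most $\kappa(M')$. Choose a polynomial $\phi$ with $\phi(z_j)=D_{jj}$ for $1\leq j\leq n$. By \eqref{eq-Y}, the operator $X:=YQ^{-1}$ has the required properties.
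\end{proof}

\begin{proof}[Proof of Corollary \ref{CorollaryQD}]
It is enough to approximate a block-diagonal contraction $T=\bigoplus_kM_k$. Apply Theorem \ref{TheoremMain} to each $M_k$ and let $T'=\bigoplus_kM_k'$. Then $\norm{T-T'}\leq\epsilon$, and $T'$ is annihilated by $\prod_{\lambda\in\Lambda_\epsilon}(z-\lambda)$. Choose matrices $X_k$ which diagonalize the $M_k'$ and satisfy $\norm{X_k}=1$ and $\norm{X_k^{-1}}\leq2\kappa_\epsilon$. Their direct sum is a similarity between $T'$ and a bounded diagonal operator. By (i) and \eqref{eq-Y}, the latter is similar to $A_\phi^{\Theta_\infty}$ for some $\phi\in H^\infty$.
\end{proof}

\section{Lower bounds}\label{SectionLower}

We first show that the factor $1/\epsilon$ in Theorem \ref{TheoremResolvent} cannot be improved.

\begin{Example}\label{ExampleJordan}
Let $n=2k$, where $2^{1-k}\leq\epsilon$, and let $J$ be the nilpotent Jordan block given by $Je_1=0$ and $Je_j=e_{j-1}$ for $j\geq2$. This is a Toeplitz matrix, so it is unitarily equivalent to a complex symmetric matrix. Suppose that $\norm{A-J}\leq\epsilon$ and that
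\begin{equation*}
\norm{(A-z)^{-1}}\leq\frac{K}{\dist(z,\sigma(A))},\qquad z\notin\sigma(A).
\end{equation*}
We claim that $K\geq1/(5\epsilon)$.

If $A$ has no eigenvalue of modulus at most $1/2$, then $\norm{A^{-1}}\leq2K$. Since $\norm{Ae_1}\leq\epsilon$, this gives $K\geq1/(2\epsilon)$.

Otherwise, let $\lambda$ be such an eigenvalue, let $x$ be a corresponding unit eigenvector, and let $P$ be the spectral projection. The matrix $A$ is diagonalizable and $\norm{P}\leq K$. Hence $y:=P^*x/\norm{P^*x}$ satisfies $A^*y=\overline\lambda y$ and $\inner{x,y}\geq1/K$. Since $\norm{(J-\lambda)x}\leq\epsilon$, we have
\begin{equation*}
\norm{J^kx}\leq|\lambda|^k+\epsilon\sum_{j<k}|\lambda|^j\leq2^{-k}+2\epsilon,
\end{equation*}
and the same bound holds for $\norm{{J^*}^ky}$. These two quantities are the norms of the last $k$ coordinates of $x$ and of the first $k$ coordinates of $y$. Thus
\begin{equation*}
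|\inner{x,y}|\leq2(2^{-k}+2\epsilon)\leq5\epsilon,
\end{equation*}
which proves the claim.

Every diagonalizable $A$ satisfies the resolvent estimate with $K=\kappa(A)$. Therefore $\kappa_\epsilon\geq1/(5\epsilon)$ in Theorem \ref{TheoremMain}.
\end{Example}

\begin{Example}
Let $M$ be a diagonal matrix whose entries form a maximal $3\epsilon$-separated subset of the closed unit disk. There are at least $1/(9\epsilon^2)$ entries, and the closed disks of radius $\epsilon$ about them are disjoint. If $\norm{M'-M}\leq\epsilon$, then the spectrum of $M+t(M'-M)$ remains in the union of these disks for $0\leq t\leq1$. By continuity, each disk contains an eigenvalue of $M'$. Hence $\#\Lambda_\epsilon\geq1/(9\epsilon^2)$, and the first estimate in \eqref{eq-Bounds} is optimal up to the logarithm.
\end{Example}

\section{Open problems}\label{SectionOpen}

There is a wide gap between Example \ref{ExampleJordan} and the second estimate in \eqref{eq-Bounds}. The exponential loss occurs in Section \ref{SectionGeneral}, where nearby eigenvalues are merged.

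\begin{Question}
Can $\kappa_\epsilon$ be bounded by a power of $1/\epsilon$? Can it be bounded by $c/\epsilon$?
\end{Question}

The symmetric part of Theorem \ref{TheoremMain} passes to infinite direct sums of complex symmetric matrices, exactly as in Corollary \ref{CorollaryQD}. It does not apply to complex symmetric operators in general.

\begin{Question}
Let $C$ be a conjugation on a separable Hilbert space. Is every operator $T$ with $T=CT^*C$ a norm limit of operators which satisfy the same identity and are similar to truncated Toeplitz operators?
\end{Question}

The proof of Theorem \ref{TheoremResolvent} depends on \eqref{eq-Norm}, that is, on having enough rank-one matrices in $\V$. The space of truncated Toeplitz operators on a fixed model space has far fewer of them \cite{Sarason}.

\begin{Question}
If $M$ is a Toeplitz matrix, can the approximants in Theorems \ref{TheoremMain} and \ref{TheoremResolvent} be chosen to be Toeplitz matrices, with constants independent of $n$?
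\end{Question}

Finally, our argument uses a global maximizer of the nonconcave function \eqref{eq-Functional}, and it does not provide an efficient way to find one.

\begin{Question}
Can a matrix satisfying the conclusions of Theorem \ref{TheoremResolvent}, perhaps with a larger absolute constant, be computed in time polynomial in $n$ and $1/\epsilon$?
\end{Question}

\begin{thebibliography}{99}

\bibitem{BKMS}
J.~Banks, A.~Kulkarni, S.~Mukherjee, and N.~Srivastava, \emph{Gaussian regularization of the pseudospectrum and Davies' conjecture}, Comm. Pure Appl. Math. \textbf{74} (2021), 2114--2131.

\bibitem{CGRW}
J.A.~Cima, S.R.~Garcia, W.T.~Ross, and W.R.~Wogen, \emph{Truncated Toeplitz operators: spatial isomorphism, unitary equivalence, and similarity}, Indiana Univ. Math. J. \textbf{59} (2010), 595--620.

\bibitem{DHS}
K.R.~Davidson, D.A.~Herrero, and N.~Salinas, \emph{Quasidiagonal operators, approximation, and $C^*$-algebras}, Indiana Univ. Math. J. \textbf{38} (1989), 973--998.

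\bibitem{Davies}
E.B.~Davies, \emph{Approximate diagonalization}, SIAM J. Matrix Anal. Appl. \textbf{29} (2007), 1051--1064.

\bibitem{GPR}
S.R.~Garcia, D.E.~Poore, and W.T.~Ross, \emph{Unitary equivalence to a truncated Toeplitz operator: analytic symbols}, Proc. Amer. Math. Soc. \textbf{140} (2012), 1281--1295.

\bibitem{GP}
S.R.~Garcia and M.~Putinar, \emph{Complex symmetric operators and applications}, Trans. Amer. Math. Soc. \textbf{358} (2006), 1285--1315.

\bibitem{HS}
U.~Haagerup and H.~Schultz, \emph{Invariant subspaces for operators in a general $\mathrm{II}_1$-factor}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 19--111.

\bibitem{Halmos}
P.R.~Halmos, \emph{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. \textbf{76} (1970), 887--933.

\bibitem{Herrero}
D.A.~Herrero, \emph{Approximation of Hilbert space operators, Vol.~1}, 2nd ed., Pitman Research Notes in Mathematics, vol.~224, Longman, Harlow, 1989.

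\bibitem{HJ}
R.A.~Horn and C.R.~Johnson, \emph{Matrix analysis}, Cambridge University Press, Cambridge, 1985.

\bibitem{MRZ}
L.W.~Marcoux, H.~Radjavi, and Y.~Zhang, \emph{On norm-limits of algebraic quasidiagonal operators}, J. Operator Theory \textbf{83} (2020), 475--494.

\bibitem{Nikolski}
N.K.~Nikolski, \emph{Treatise on the shift operator}, Springer-Verlag, Berlin, 1986.

\bibitem{OL}
R.~O'Loughlin, \emph{Semialgebraic dimension and truncated Toeplitz models for complex symmetric matrices}, preprint (2026), arXiv:2607.14019.

\bibitem{Reid}
M.~Reid, \emph{The complete intersection of two or more quadrics}, Ph.D. thesis, University of Cambridge, 1972.

\bibitem{Sarason}
D.~Sarason, \emph{Algebraic properties of truncated Toeplitz operators}, Oper. Matrices \textbf{1} (2007), 491--526.

\bibitem{TE}
L.N.~Trefethen and M.~Embree, \emph{Spectra and pseudospectra}, Princeton University Press, Princeton, 2005.

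\end{thebibliography}

\end{document}
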